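\documentclass[a4paper,12pt]{article}
\usepackage[text={6.5in,8.4in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Dxa}{{}_xD^a_\delta}

\title{On unique continuation and Sturm's comparison principle for nonlinear stochastic heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two solutions of a stochastic heat equation never touch if their initial data are distinct and ordered. We describe how they can touch when the data are not ordered. The coefficients are Lipschitz, the initial data are signed measures, and the noise is space-time white on $\R$ or spatially colored on $\R^d$. We prove that almost surely, at every space-time point, the difference of two distinct solutions is asymptotic to a nonzero caloric polynomial. This gives backward uniqueness and strong unique continuation, path by path. It also shows that the set where the solutions agree is countably $(d-1)$-rectifiable at all times. In dimension one we obtain the theorem of Sturm and Angenent: contact points are isolated, they are never created, and their number is at most the number of sign changes of the initial difference. We also prove backward uniqueness for the stochastic fractional heat equation.
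\end{abstract}

\section{Introduction}

For deterministic parabolic equations, the strong comparison principle is the simplest case of a theory that needs no order between the initial data. Two different solutions cannot merge at a later time \cite{LM}. They cannot agree to infinite order at any point \cite{XYC,EV,Poon}, and the set where they agree has codimension at least one \cite{XYC,HL}. On the line they meet at isolated points, whose number can only decrease. This last fact goes back to Sturm. In the forms given by Matano \cite{Matano} and Angenent \cite{Angenent}, it is a basic tool in the dynamics of reaction-diffusion equations.

In this paper, we prove sample-path versions of these statements for the equation
\begin{equation}\label{E:SHE}
\begin{cases}
\left(\dfrac{\partial}{\partial t}-\dfrac12\Delta\right)u(t,x)=f(u(t,x))+\rho(u(t,x))\dot W(t,x), & t\in\R_+^*:=\,]0,\infty[\,,\ x\in\R^d,\\
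u(0,\cdot)=\mu,
\end{cases}
\end{equation}
where $f$ and $\rho$ are Lipschitz continuous. The Gaussian noise $\dot W$ is white in time and homogeneous in space, with a nonnegative covariance measure as in \cite{Dalang}. We assume that it has a spectral density bounded by $C|\xi|^{\beta-d}$, where
\[
0<\beta<2\wedge d\qquad\text{or}\qquad \beta=d=1,
\]
and we put $\chi:=1-\beta/2$. The main example is space-time white noise, for which $\beta=d=1$ and $\chi=1/2$. Every Riesz covariance $|x|^{-\beta}$ that satisfies Dalang's condition is also covered.

The ordered case is well understood. Mueller \cite{Mueller} and Shiga \cite{Shiga} proved the strong comparison principle for white noise. Chen and Kim \cite{CK} extended it to measure-valued data and fractional operators, and Chen and Huang \cite{CH} extended it to $\R^d$. These proofs propagate a positive lower bound, so they do not apply to a difference that changes sign.

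The results on unordered data that we know of are of three kinds. Backward uniqueness is proved in \cite{BR,BN} for linear noise terms that are regular in space. Unique continuation is proved in \cite{LL,LY,Zhang} for equations driven by a single Brownian motion, under the hypothesis that the solution vanishes for almost every realization of the noise. Finally, for the linear equation with white noise, the Karlin--McGregor determinants of the Green function are strictly positive \cite{LW,OW}. This bounds the number of zeros when the initial data have finitely many sign changes, and it is the closest earlier result to part (3) of Theorem \ref{T:Sturm} below. For general data and multiplicative white noise, we are not aware of an earlier proof even of backward uniqueness.

To state the results, let $\calM_H(\R^d)$ be the set of signed Radon measures $\mu$ such that $\int e^{-\epsilon|x|^2}|\mu|(\ud x)<\infty$ for all $\epsilon>0$. Let $u_1$ and $u_2$ solve \eqref{E:SHE} with the same noise and with initial data $\mu_1,\mu_2\in\calM_H(\R^d)$. Put
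\[
v:=u_1-u_2,\qquad Z_t:=\{x\in\R^d: v(t,x)=0\}.
\]
A function is \emph{caloric} if it solves $\partial_th=\frac12\Delta h$. A polynomial $P$ is \emph{homogeneous of degree $n$} if $P(r^2t,rx)=r^nP(t,x)$.

\begin{theorem}[Unique continuation]\label{T:UC}
Suppose that $\mu_1\ne\mu_2$. With probability one, for every $(t_0,x_0)\in\R_+^*\times\R^d$ there is a nonzero caloric polynomial $P$, homogeneous of some degree $n\ge0$, such that for all $\alpha<\chi$,
\begin{equation}\label{E:Exp}
v(t_0+t,x_0+x)=P(t,x)+O\left((|t|^{1/2}+|x|)^{n+\alpha}\right)\quad\text{as }(t,x)\to0.
\end{equation}
\end{theorem}

Since $P(t,\cdot)=e^{t\Delta/2}P(0,\cdot)$, the polynomial $P(0,\cdot)$ is nonzero. Hence there is no time at which $u_1(t,\cdot)$ and $u_2(t,\cdot)$ agree on an open set, or even to infinite order at one point. The Lipschitz assumption cannot be relaxed to a H\"older one, because solutions may then have compact support \cite{MP}; see also \cite{HKY}.

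We call a zero of $v$ a \emph{contact}, and we call the integer $n\ge1$ in \eqref{E:Exp} its \emph{order}. A contact of order one is \emph{simple}. In general $v(t,\cdot)$ is only H\"older continuous, and for white noise it is typically as rough as a Brownian path. Nevertheless, \eqref{E:Exp} shows that the spatial gradient $\nabla v$ exists at every contact. The set of contacts is correspondingly regular.

\begin{theorem}[Contact set]\label{T:Set}
Suppose that $\mu_1\ne\mu_2$. The following statements hold with probability one.\\
(1) For every $t>0$, the set $Z_t$ is covered by countably many Lipschitz hypersurfaces. In particular, its Hausdorff dimension is at most $d-1$.\\
(2) Near each simple contact, after a rotation of $\R^d$, the contacts form a graph $x_d=g(t,x_1,\dots,x_{d-1})$. For all $\alpha\in\,]0,\chi[\,$, the function $g$ is $C^{1+\alpha}$ in space and $C^{(1+\alpha)/2}$ in time.
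\end{theorem}

Now let $d=1$. For an interval $I$, let $N(t,I)$ be the sum of the orders of the contacts in $\{t\}\times I$. The number of sign changes $\mathsf S(\mu)\le\infty$ of a measure or function $\mu$ is the least $m$ such that $\R$ splits into $m+1$ intervals, possibly single points, on each of which $\mu\ge0$ or $\mu\le0$.

\begin{theorem}[Sturm's comparison principle]\label{T:Sturm}
Suppose that $d=1$ and $\mu_1\ne\mu_2$. The following statements hold with probability one.\\
(1) The set $Z_t$ is discrete for every $t>0$. Let $(t_0,x_0)$ be a contact of order $n$, let $\epsilon>0$ be small, and let $t$ be close enough to $t_0$. Then $Z_t\cap[x_0-\epsilon,x_0+\epsilon]$ has exactly $n$ points if $t<t_0$, and exactly $n-2\lfloor n/2\rfloor$ points if $t>t_0$. All of them are simple.\\
(2) If $I$ is a compact interval whose endpoints are not contacts during $[t_1,t_2]\subset\R_+^*$, then $N(\cdot,I)$ is finite and nonincreasing on $[t_1,t_2]$. Each contact of order $n$ lowers it by $2\lfloor n/2\rfloor$.\\
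(3) For every $t>0$, we have $N(t,\R)\le\mathsf S(\mu_1-\mu_2)$.
\end{theorem}

The strong comparison principle for the Laplacian is the case $\mathsf S(\mu_1-\mu_2)=0$. For an unordered example, take Dirac masses at two different points. At every time the two solutions then meet at most once, and they meet transversally. For white noise, the meeting point moves along a curve that is locally H\"older continuous of every order below $3/4$.

Our last result concerns the equation studied in \cite{CK},
\begin{equation}\label{E:Frac}
\left(\frac{\partial}{\partial t}-\Dxa\right)u(t,x)=\rho(u(t,x))\dot W(t,x),\qquad t>0,\ x\in\R.
\end{equation}
Here $\dot W$ is space-time white noise, and $\Dxa$ has symbol $-|\xi|^ae^{-i\delta\pi\,\mathrm{sgn}(\xi)/2}$. The initial data belong to the set $\calM_a(\R)$ of measures with $\sup_y\int(1+|x-y|^{1+a})^{-1}|\mu|(\ud x)<\infty$.

\begin{theorem}[Backward uniqueness]\label{T:Frac}
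Let $1<a<2$ and $|\delta|\le2-a$, and let $u_1,u_2$ solve \eqref{E:Frac} with distinct initial data in $\calM_a(\R)$. Then
\[
\PP\left(u_1(t,\cdot)\not\equiv u_2(t,\cdot)\ \text{for all }t>0\right)=1.
\]
If $|\delta|<2-a$, then almost surely $u_1$ and $u_2$ agree on no nonempty open subset of $\R_+^*\times\R$.
\end{theorem}

As in the usual comparison principle, the null sets in these theorems depend on the pair of initial data. We do not claim an analogue of Theorem \ref{T:Sturm} for $a<2$.

There are two obstacles to the classical methods. The Dirichlet energy of $v$ is in general infinite, so the usual frequency function is not defined. Also, the event that $v$ vanishes at $(t_0,x_0)$ is not known before time $t_0$, so an inequality between expectations says little about it.

We expand $v$ in Hermite functions in the self-similar variables around $(t_0,x_0)$, as in \cite{Angenent,XYC}. The modes above a level $\kappa$ are solved forward in time, and the others are solved backward, path by path. Hermite functions of high degree are spread out, so the total contribution of the noise is smaller than the solution by a power of $\kappa$. This yields a three-time inequality, modeled on Simon's three-annulus lemma \cite{Simon}, which fails with probability smaller than any power of $1/\kappa$ and of the scale. That is enough to treat all points at once. Bounds on Hermite projections were used for deterministic unique continuation in \cite{EV}. The local expansion comes from approximation by caloric functions, in the manner of Campanato and Caffarelli \cite{Caffarelli}.

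Section \ref{S:Pre} collects the preliminaries. Theorems \ref{T:UC}--\ref{T:Frac} are proved in Sections \ref{S:UC}--\ref{S:Frac}, in this order. Three technical lemmas are proved in the Appendix.

\section{Notation and some preliminaries}\label{S:Pre}

Let $G(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/(2t)}$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and pairing of $L^2(\R^d)$. For $z=(t,x)$, let $|z|_*:=|t|^{1/2}\vee|x|$, and put
\[
Q(z,r):=\{z':|z'-z|_*<r\},\qquad M(z,r):=\sup_{Q(z,r)}|v|.
\]
Let $L$ be a Lipschitz constant for both $f$ and $\rho$.

Define $\calE(g):=\iint g(x)g(y)|x-y|^{-\beta}\ud x\,\ud y$ if $\beta<d$, and $\calE(g):=\|g\|^2$ if $\beta=d=1$. In both cases $\calE(r^{-d}g(\cdot/r))=r^{-\beta}\calE(g)$. By the assumption on the spectral density, the martingale $\int_0^t\!\int g\,W(\ud s,\ud y)$ has quadratic variation with density at most $C\calE(g(t,\cdot))$. The Burkholder--Davis--Gundy and Minkowski inequalities give, for $p\ge2$,
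\begin{equation}\label{E:BDG}
\Big\|\int_0^t\!\!\int g(s,y)W(\ud s,\ud y)\Big\|_p^2\le C_p\int_0^t\calE\big(\|g(s,\cdot)\|_p\big)\,\ud s .
\end{equation}

Solutions are understood in the mild sense. We recall their construction, following \cite{CD,CH}. Let $J(t,\cdot):=1+|\mu|*G(t,\cdot)$. As a function of $y$, the ratio $G(t-s,x-y)J(s,y)/J(t,x)$ is a mixture of Gaussian densities of variance $s(t-s)/t$. So it has integral one, and
\begin{equation}\label{E:J}
\calE\big(G(t-s,x-\cdot)J(s,\cdot)\big)\le CJ(t,x)^2\left(s^{-\beta/2}+(t-s)^{-\beta/2}\right).
\end{equation}
By \eqref{E:BDG}, the Picard map is therefore a contraction in the norm $\sup_{t,x}e^{-\lambda t}\|u(t,x)\|_p/J(t,x)$ when $\lambda$ is large. In particular, $\|u(t,x)\|_p\le Ce^{\epsilon|x|^2}$ for each $\epsilon>0$, locally uniformly in $t>0$.

\begin{lemma}\label{L:Holder}
Let $0\le s<T$, $0<\alpha<\chi$ and $0\le\epsilon\le1/(16T)$, and let $p$ be large. Suppose that $g_1,g_2$ are predictable and $\|g_i(t,y)\|_p\le e^{\epsilon|y|^2}$. Then
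\[
I(t,x):=\int_s^t\!\!\int G(t-t',x-y)\left[g_1(t',y)\,\ud t'\ud y+g_2(t',y)W(\ud t',\ud y)\right]
\]
has a continuous version. Its $\alpha$-H\"older seminorm for $|\cdot|_*$ on $[s,T]\times B(x,1)$ has $L^p(\Omega)$ norm at most $Ce^{4\epsilon|x|^2}$, where $C$ does not depend on $s$, $x$, $g_1$ or $g_2$.
\end{lemma}

Restart the equation at time $1/(2T)$, apply the lemma with a small $\epsilon$, and sum over a cover of $\R^d$ by unit balls. It follows that $u_1$ and $u_2$ are continuous, and that for each $T>1$ there is an a.s.\ finite $K$ with
\begin{equation}\label{E:Growth}
|v(t,x)|\le Ke^{|x|^2}\qquad\text{on }[1/T,T]\times\R^d .
\end{equation}

Put $b:=(\rho(u_1)-\rho(u_2))/v$ and $c:=(f(u_1)-f(u_2))/v$, with $0/0:=0$. These fields are predictable and bounded by $L$. The difference $v$ solves the linear equation driven by
\[
V(\ud s,\ud y):=c(s,y)\,\ud s\,\ud y+b(s,y)W(\ud s,\ud y).
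\]
By the stochastic Fubini theorem, for $0<s<t$,
\begin{equation}\label{E:Weak}
\langle v(t),\phi(t)\rangle-\langle v(s),\phi(s)\rangle=\int_s^t\big\langle v,(\partial_t+\tfrac12\Delta)\phi\big\rangle\,\ud t'+\int_s^t\!\!\int\phi\,v\,V(\ud t',\ud y).
\end{equation}
Here $\phi$ may be smooth with compact support, or a spatial derivative of $G(t_0-t,x-x_0)$ with $t<t_0$.

Let $h_\bk$, $\bk\in\mathbb N^d$, be the Hermite polynomials that are orthonormal for the weight $G(1,\cdot)$. The functions $\psi_\bk:=h_\bk\,G(1,\cdot)^{1/2}$ form an orthonormal basis of $L^2(\R^d)$. Let $\Pi_n$ be the projection onto the span of those with $|\bk|:=k_1+\dots+k_d=n$. The next lemma says that the noise acts weakly on each high eigenspace.

\begin{lemma}\label{L:Hermite}
There are $\nu\in\,]0,1/2[$ and $C$ such that, for all $n\ge0$ and $g\in L^2(\R^d)$,
\[
\sum_{|\bk|=n}\calE(\psi_\bk g)\le C(1+n)^{-2\nu}\|g\|^2 .
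\]
\end{lemma}

Finally, let $[m]_\eta$ denote the $\eta$-H\"older seminorm of a path $m$.

\begin{lemma}\label{L:Mart}
Let $m$ be a continuous martingale on $[0,S]$ with values in a Hilbert space, and suppose that $\ud\langle m\rangle_s\le\Lambda^2\ud s$. Let $0<\eta<1/2$. Then $\|[m]_\eta\|_p\le C\Lambda$ for all $p$. If $k$ is a smooth monotone function on a subinterval, and $0\le k(s)\le e^{-\lambda|s-\sigma|}$ for some $\sigma$ and $\lambda\ge0$, then pathwise
\[
\Big|\int k\,\ud m\Big|\le C(1+\lambda)^{-\eta}[m]_\eta .
\]
The constants depend only on $p$, $\eta$ and an upper bound for $S$.
\end{lemma}

\section{Proof of Theorem \ref{T:UC}}\label{S:UC}

In this section $\kappa\in\{\frac32,\frac52,\dots\}$. For $z=(t_0,x_0)$ and $0<t<t_0$, define
\[
X_\kappa(z,t):=(t_0-t)^{-\kappa/2}\left(\int v(t,x)^2\,G(t_0-t,x-x_0)\,\ud x\right)^{1/2}.
\]
By \eqref{E:Growth}, this is finite and continuous in $t$ when $t_0-t\le1/8$. We begin with the three-time inequality.

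\begin{lemma}\label{L:Three}
There is $\tau_*>0$ with the following property. Fix $z=(t_0,x_0)$ and times $0<s_-<s<s_+<t_0$ such that
\[
\tau:=t_0-s_-\le\tau_*\qquad\text{and}\qquad\frac{t_0-s_-}{t_0-s},\ \frac{t_0-s}{t_0-s_+}\in[e^{20},e^{30}].
\]
Write $X:=X_\kappa(z,\cdot)$ and $X^*:=\max_{[s_-,s_+]}X$. Then for all $\Lambda>0$ and $p\ge2$,
\[
\PP\left(\tfrac12\Lambda\le X^*\le\Lambda,\ \ X(s)>\tfrac1{16}\big(X(s_-)\vee X(s_+)\big)\right)\le C_p\left(\tau^\chi\kappa^{-\nu}\right)^{p/2}.
\]
The constant $C_p$ does not depend on $z$, $\kappa$, $\Lambda$ or the three times.
\end{lemma}

\begin{proof}
Choose $\tau_*\le1/8$ with $8L\tau_*\le1/200$.

\medskip\noindent\textbf{Step 1.} Put $r_\sigma:=\sqrt\tau\,e^{-\sigma}$ and $t(\sigma):=t_0-r_\sigma^2$. The interval $[s_-,s_+]$ corresponds to $\sigma\in[0,S]$ with $S\le30$, and $s$ corresponds to a point of $[10,S-10]$. Define
\[
w(\sigma,y):=r_\sigma^{-\kappa}\,v(t(\sigma),x_0+r_\sigma y)\,G(1,y)^{1/2},
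\]
so that $\|w(\sigma)\|=X(t(\sigma))$. Let $\tilde b$ and $\tilde c$ be $b$ and $c$ in the variables $(\sigma,y)$. For $|\bk|=n$, the function
\[
\phi_\bk(t(\sigma),x_0+r_\sigma y):=r_\sigma^{-n-d}h_\bk(y)G(1,y)
\]
is a constant multiple of $\partial_x^\bk G(t_0-t,x-x_0)$. It solves the backward heat equation, and $\langle w,\psi_\bk\rangle=r_\sigma^{n-\kappa}\langle v,\phi_\bk\rangle$. Since $\ud t=2r_\sigma^2\ud\sigma$, equation \eqref{E:Weak} shows that $w_n:=\Pi_nw$ satisfies
\begin{equation}\label{E:Modes}
\ud w_n=(\kappa-n)w_n\,\ud\sigma+\Pi_nF\,\ud\sigma+\ud m_n,\qquad F:=2r_\sigma^2\,\tilde c\,w .
\end{equation}
Here $m_n$ is a martingale with values in the range of $\Pi_n$. Its coordinate along $\psi_\bk$ is the integral of $r_\sigma^{-d}(\psi_\bk\tilde bw)((x-x_0)/r_\sigma)$ against $W$. By the scaling of $\calE$ and Lemma \ref{L:Hermite},
\[
\ud\langle m_n\rangle\le Cr_\sigma^{2-\beta}\sum_{|\bk|=n}\calE(\psi_\bk\tilde bw)\,\ud\sigma\le C\tau^\chi(1+n)^{-2\nu}\|w\|^2\,\ud\sigma .
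\]

\medskip\noindent\textbf{Step 2.} Let $\bar m_n:=\int 1_{\{\|w\|\le\Lambda\}}\ud m_n$. On $\{X^*\le\Lambda\}$ it has the same increments as $m_n$. Put $\eta:=(1-\nu)/2$ and
\[
R^2:=\sum_{n\ge0}|n-\kappa|^{-2\eta}\,[\bar m_n]_\eta^2 .
\]
By Lemma \ref{L:Mart} and Minkowski's inequality,
\begin{equation}\label{E:R}
\|R\|_p^2\le C_p\,\tau^\chi\Lambda^2\sum_{n\ge0}|n-\kappa|^{\nu-1}(1+n)^{-2\nu}\le C_p\,\tau^\chi\kappa^{-\nu}\Lambda^2 .
\end{equation}
For the last bound, split the sum at $\kappa/2$ and $2\kappa$.

\medskip\noindent\textbf{Step 3.} Let $\lambda_n:=|n-\kappa|\ge1/2$. Equation \eqref{E:Modes} gives the pathwise identities
\begin{align*}
w_n(\sigma)&=e^{-\lambda_n\sigma}w_n(0)+\int_0^\sigma e^{-\lambda_n(\sigma-\sigma')}\left(\Pi_nF\,\ud\sigma'+\ud m_n\right),&&n>\kappa,\\
w_n(\sigma)&=e^{-\lambda_n(S-\sigma)}w_n(S)-\int_\sigma^Se^{-\lambda_n(\sigma'-\sigma)}\left(\Pi_nF\,\ud\sigma'+\ud m_n\right),&&n<\kappa .
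\end{align*}
The kernels are deterministic, so no anticipating integral occurs. Use orthogonality, Lemma \ref{L:Mart} and the bound $\|F\|\le2L\tau X^*$. On $\{X^*\le\Lambda\}$ we obtain, for all $\sigma\in[0,S]$,
\[
\|w(\sigma)\|\le e^{-\sigma/2}X(s_-)+e^{-(S-\sigma)/2}X(s_+)+8L\tau X^*+C_1R .
\]
Suppose also that $X^*\ge\Lambda/2$ and $C_1R\le\Lambda/400$. Then the last two terms add up to at most $X^*/100$. Put $Y:=X(s_-)\vee X(s_+)$. Maximizing over $\sigma$ gives $X^*\le3Y$, and hence
\[
X(s)\le\left(2e^{-5}+\tfrac3{100}\right)Y\le\tfrac1{16}Y .
\]
So the event in the lemma is contained in $\{C_1R>\Lambda/400\}$, and \eqref{E:R} bounds its probability.
\end{proof}

\begin{proposition}\label{P:Finite}
With probability one, the following holds for every $z=(t_0,x_0)\in\R_+^*\times\R^d$. If $v(t,\cdot)\not\equiv0$ for all $t<t_0$ close to $t_0$, then
\[
n(z):=\sup\{m\ge0: M(z,r)=O(r^m)\text{ as }r\to0\}<\infty .
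\]
\end{proposition}

\begin{proof}
It suffices to treat $z$ in a compact box $D\subset[2/T,T]\times\R^d$. Let $K$ be as in \eqref{E:Growth}.

\medskip\noindent\textbf{Step 1.} We first move the center. Let $z,z'\in D$ and $\tau:=t_0-t$, and assume that the Euclidean distance $|z-z'|$ is at most $\tau^3/\kappa$. We claim that
\begin{equation}\label{E:Move}
X_\kappa(z',t)\le3\left(X_\kappa(z,t)\vee1\right),
\end{equation}
provided that $\tau$ is below a deterministic constant and $\kappa$ is above a threshold that depends only on $K$ and $D$.

On $\{|x-x_0|^2\le\kappa\}$, the gradient of $\log[\tau^{-\kappa}G(\tau,x-x_0)]$ with respect to the center is at most $C\kappa/\tau^2$ along the segment from $z$ to $z'$. So the weight changes by a factor of at most $e^{C\tau}\le4$. On the complement, $|x-x_0'|\ge|x-x_0|/2$. Since $t_0'-t\in[\tau/2,2\tau]$, the contribution of the complement to $X_\kappa(z',t)^2$ is at most
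\[
CK^2(2/\tau)^\kappa\int_{|y|^2>\kappa}\tau^{-d/2}e^{4|y|^2-|y|^2/(16\tau)}\,\ud y\le CK^2(2/\tau)^\kappa e^{-\kappa/(32\tau)}\le CK^2e^{-\kappa}\le1 .
\]
This proves \eqref{E:Move}.

\medskip\noindent\textbf{Step 2.} Put $\tau_j:=2^{-36j}$ and fix a large deterministic $j_0$. For $j\ge j_0$, let $D_{\kappa,j}\subset D$ be a grid that comes within distance $\tau_{j+1}^4/\kappa$ of every point of $D$. Consider the event of Lemma \ref{L:Three} for
\begin{itemize}
\item every center $z'=(t_0',x_0')\in D_{\kappa,j}$,
\item every triple of times in $\tau_{j+1}\Z\cap[t_0'-3\tau_{j-1},t_0'[$ that satisfies the hypothesis of the lemma,
\item every level $\Lambda=2^i$ with $1\le i\le\kappa/\tau_{j+1}$.
\end{itemize}
For given $(\kappa,j)$ there are at most $C(\kappa/\tau_j)^{C}$ such events. Each has probability at most $C_p(\tau_j^\chi\kappa^{-\nu})^{p/2}$. For large $p$, the sum over all $(\kappa,j)$ is finite. So a.s., for all large $\kappa$, none of these events occurs for any $j\ge j_0$.

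\medskip\noindent\textbf{Step 3.} Let $z\in D$ be arbitrary. Let $s_j\in\tau_j\Z$ be the time with $t_0-s_j\in[\tau_j,2\tau_j[\,$, and put $X_j:=X_\kappa(z,s_j)$. Given $j\ge j_0$, let $z'$ be a point of $D_{\kappa,j}$ nearest to $z$. For $|i-j|\le1$ we have $t_0'-s_i\in[\tau_i/2,3\tau_i]$, so $(s_{j-1},s_j,s_{j+1})$ is one of the triples of Step 2. For large $\kappa$, the corresponding maximum satisfies
\[
X^*\le CK(2/\tau_{j+1})^{\kappa/2}\le2^{\kappa/\tau_{j+1}} .
\]
Thus either $X^*<1$ or one of the levels of Step 2 applies. In both cases,
\[
X_\kappa(z',s_j)\le\max\left\{1,\ \tfrac1{16}X_\kappa(z',s_{j-1}),\ \tfrac1{16}X_\kappa(z',s_{j+1})\right\}.
\]
Apply \eqref{E:Move} in both directions. For all large $\kappa$ and all $j\ge j_0$, we get
\begin{equation}\label{E:Rec}
X_j\le\max\left\{3,\ \tfrac9{16}X_{j-1},\ \tfrac9{16}X_{j+1}\right\}.
\end{equation}

Now choose $j\ge j_0$ with $v(s_j,\cdot)\not\equiv0$. As $\kappa\to\infty$, we have $X_j\to\infty$ and $X_{j-1}/X_j\to0$. Fix a large $\kappa$ with $X_j>3$ and $X_j\ge X_{j-1}$. By \eqref{E:Rec} and induction,
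\[
3<X_j\le X_{j+1}\le X_{j+2}\le\cdots .
\]
If $n(z)=\infty$, then by \eqref{E:Growth} we have $|v(t,x)|\le C|(t,x)-z|_*^{\kappa+1}e^{|x|^2}$ for all $x$ and all $t$ near $t_0$. This forces $X_i\to0$, which is a contradiction.
\end{proof}

The next lemma approximates $v$ by caloric functions, with an error proportional to the local size of $v$.

\begin{lemma}\label{L:Approx}
Let $0<\alpha<\chi$ and let $D\subset\R_+^*\times\R^d$ be compact. Almost surely there is $r_0>0$ with the following property. For all $z\in D$ and $r\le r_0$, there is a caloric function $h$ on $Q(z,r/6)$ such that
\[
\sup_{Q(z,r/6)}|v-h|\le r^\alpha M(z,r)+2^{-1/r}.
\]
\end{lemma}

\begin{proof}
For each small dyadic $\ell$, cover $D$ by $O(\ell^{-d-2})$ sets $Q(z',\ell)$ with $z'\in D$. For $Q:=Q(z',2\ell)$, put
\[
I_Q(t,x):=\int_0^t\!\!\int G(t-s,x-y)\,1_Q(s,y)\,v(s,y)\,V(\ud s,\ud y).
\]
Both $v$ and $I_Q$ solve the same inhomogeneous heat equation in $Q$ in the sense of distributions; see \eqref{E:Weak}. By Weyl's lemma, $v-I_Q$ is a.s.\ caloric in $Q$.

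For $\Lambda=2^i$ with $|i|\le1/\ell$, define $I_{Q,\Lambda}$ in the same way, with $v$ truncated at $\pm\Lambda$. Then $I_Q=I_{Q,\Lambda}$ a.s.\ on $\{\sup_Q|v|\le\Lambda\}$. Fix $\alpha'\in\,]\alpha,\chi[\,$. Since $I_{Q,\Lambda}$ vanishes at the initial time of $Q$, Lemma \ref{L:Holder} with $\epsilon=0$ gives
\[
\PP\Big(\sup_Q|I_{Q,\Lambda}|>\tfrac12\ell^\alpha\Lambda\Big)\le C_p\,\ell^{(\alpha'-\alpha)p}.
\]
By the Borel--Cantelli lemma, a.s.\ none of these events occurs when $\ell$ is small.

Given $z$ and a small $r$, take a dyadic $\ell\in[r/6,r/3]$ and $z'$ with $z\in Q(z',\ell)$. Then $Q(z,r/6)\subset Q\subset Q(z,r)$. The least level $\Lambda\ge\sup_Q|v|$ satisfies $\Lambda\le2M(z,r)+2^{-1/\ell}$. So $h:=v-I_Q$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:UC}]
Work on the event where Proposition \ref{P:Finite} holds and Lemma \ref{L:Approx} holds for all rational $\alpha$ and for an exhausting sequence of compact sets. The lemma then holds for all $\alpha$ and $D$.

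\medskip\noindent\textbf{Step 1.} We show that \eqref{E:Exp} holds at every $z$ with $n:=n(z)<\infty$. Choose $m\ge0$ with $M(z,r)=O(r^m)$, and choose $\alpha<\chi$, so that $\gamma:=m+\alpha$ exceeds $n$ and is not an integer. The number $\gamma$ can be taken arbitrarily close to $n+\chi$.

Let $r_j:=2^{-j}$. For $j$ at least some $j_1$, Lemma \ref{L:Approx} gives caloric functions $h_j$ with $|v-h_j|\le Cr_j^\gamma$ on $Q(z,r_j)$. Put $g_{j_1}:=h_{j_1}$ and $g_j:=h_j-h_{j-1}$ for $j>j_1$. Then $|g_j|\le Cr_j^\gamma$ on $Q(z,r_j)$. Let $T_j$ be the Taylor polynomial of $g_j$ at $z$ of degree $N:=\lfloor\gamma\rfloor$, where $t$ has degree two. It is caloric. By the interior derivative estimates for the heat equation, on $Q(z,r)$ we have
\[
|g_j-T_j|\le Cr_j^\gamma(r/r_j)^{N+1}\quad\text{if }r\le r_j,\qquad|T_j|\le Cr_j^\gamma(r/r_j)^N\quad\text{if }r\ge r_j .
\]
Since $N<\gamma<N+1$, the series $\sum_jT_j$ converges to a caloric polynomial $P(\cdot-z)$ of degree at most $N$. On $Q(z,r_k)$,
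\[
v-P(\cdot-z)=(v-h_k)+\sum_{j\le k}(g_j-T_j)-\sum_{j>k}T_j=O(r_k^\gamma).
\]
Because $\gamma>n$, the polynomial $P$ is nonzero. If its lowest homogeneous part has degree $n'$, then $M(z,r)\asymp r^{n'}$, so $n'=n$. Since $\gamma<n+1$, we conclude that $P$ is homogeneous of degree $n$. It therefore does not depend on $\gamma$, and \eqref{E:Exp} follows.

\medskip\noindent\textbf{Step 2.} The set $\mathcal T:=\{t>0:v(t,\cdot)\not\equiv0\}$ is open. Suppose that it contains an interval $]t_1,t_0[\,$. By Proposition \ref{P:Finite} and Step 1, \eqref{E:Exp} holds at $(t_0,x_0)$ for every $x_0$. As $P(0,\cdot)\not\equiv0$, it follows that $t_0\in\mathcal T$. So $\mathcal T$ is empty or a half-line. It remains to show that it accumulates at $0$.

Let $\mu:=\mu_1-\mu_2$. The Laplace transform of the nonzero measure $e^{-|y|^2/2}\mu(\ud y)$ does not vanish identically, so $(\mu*G(1,\cdot))(x)\ne0$ for some $x$. For $t<1$,
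\[
\langle v(t),G(1-t,x-\cdot)\rangle=(\mu*G(1,\cdot))(x)+\int_0^t\!\!\int G(1-s,x-y)v(s,y)V(\ud s,\ud y).
\]
By \eqref{E:BDG} and \eqref{E:J}, the last term tends to $0$ in $L^2(\Omega)$ as $t\to0$, and hence a.s.\ along a sequence. Therefore $\mathcal T=\R_+^*$ a.s., and Theorem \ref{T:UC} is proved.
\end{proof}

\section{Proof of Theorem \ref{T:Set}}\label{S:Set}

The arguments in this section are deterministic, on the event used in the previous proof. For $z=(t_0,x_0)$ and $q\in\R^d$, put
\[
E(z,r,q):=r^{-1}\sup_{(t,x)\in Q(z,r)}|v(t,x)-q\cdot(x-x_0)| .
\]
The following lemma replaces the gradient estimates that are used for deterministic equations. It holds only at contacts.

\begin{lemma}\label{L:Grad}
Let $0<\alpha<\chi$ and let $D\subset\R_+^*\times\R^d$ be compact. There are random constants $\bar r>0$ and $C$ such that, for all contacts $z\in D$, all $r\le\bar r$ and all $q\in\R^d$,
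\begin{gather}
|\nabla v(z)-q|\le C\left(E(z,r,q)+r^\alpha|q|+2^{-1/(2r)}\right),\label{E:Grad1}\\
E(z,r,\nabla v(z))\le Cr^\alpha .\label{E:Grad2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\theta\in\,]0,1/12[$ and $r_k:=\theta^kr$. Let $h_k$ be the caloric function given by Lemma \ref{L:Approx} for the radius $r_k$. Define $q_0:=q$, $q_{k+1}:=\nabla h_k(z)$, and
\[
E_k:=E(z,r_k,q_k),\qquad e_k:=r_k^\alpha(|q_k|+E_k)+r_k^{-1}2^{-1/r_k}.
\]
On $Q(z,r_k/6)$ we have $|v-h_k|\le e_kr_k$. Since $v(z)=0$, this gives $|h_k(z)|\le e_kr_k$. The caloric function $h_k-q_k\cdot(x-x_0)$ is bounded by $(E_k+e_k)r_k$ on the same set. By the interior estimates, for some $C_0=C_0(d)$,
\begin{equation}\label{E:Iter}
|q_{k+1}-q_k|\le C_0(E_k+e_k),\qquad E_{k+1}\le C_0\theta(E_k+e_k)+2e_k/\theta .
\end{equation}
Fix $\theta$ with $C_0\theta\le\theta^\chi\le1/2$, and let $\Sigma_m:=\sum_{k\le m}(E_k+|q_{k+1}-q_k|)$. Summing \eqref{E:Iter} gives
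\[
\Sigma_m\le CE_0+C\sum_{k\le m}e_k\le CE_0+Cr^\alpha(|q|+\Sigma_m)+C2^{-1/(2r)}.
\]
If $\bar r$ is small, the term containing $\Sigma_m$ on the right can be absorbed. Then $E_k\to0$ and $q_k$ converges, so its limit is $\nabla v(z)$. This proves \eqref{E:Grad1}.

Now take $r=\bar r$ and $q=0$. Then $e_k\le Cr_k^\alpha$, uniformly in $z$. Since $\theta^\chi<\theta^\alpha$, \eqref{E:Iter} gives $E_k\le Cr_k^\alpha$ and $|q_k-\nabla v(z)|\le Cr_k^\alpha$. This proves \eqref{E:Grad2}.
\end{proof}

We will use the following observation twice. Suppose that a continuous function has opposite signs at the ends of a compact interval and a positive derivative at each of its zeros. Then it has exactly one zero. Indeed, its zeros are isolated, and two consecutive zeros cannot both be upward crossings.

\begin{proof}[Proof of Theorem \ref{T:Set}]
We first prove part (1). Fix a countable dense set of unit vectors. If $x_0\in Z_t$, then $P(0,\pm e)\ne0$ for one of these vectors $e$. By \eqref{E:Exp}, there is an integer $k\ge2$ such that
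\[
x_0+y\notin Z_t\qquad\text{whenever }0<|y|<1/k\text{ and }|y\cdot e|\ge(1-1/k)|y| .
\]
For fixed $(e,k)$, the points of $Z_t$ that have this property and lie in a given ball of diameter less than $1/k$ belong to a Lipschitz graph over $e^\perp$. Countably many such graphs cover $Z_t$.

Now we prove part (2). Let $z=(t,x)$ and $z'=(t',x')$ be contacts in a compact set, with $r:=|z-z'|_*$ small. By \eqref{E:Grad2},
\begin{equation}\label{E:Flat}
|\nabla v(z)\cdot(x'-x)|\le Cr^{1+\alpha}.
\end{equation}
Together with \eqref{E:Grad2} at radius $2r$, this gives $E(z',r,\nabla v(z))\le Cr^\alpha$. So \eqref{E:Grad1} yields $|\nabla v(z')-\nabla v(z)|\le Cr^\alpha$.

At a simple contact, rotate the coordinates so that $\nabla v$ points in the direction of $x_d$. Then $\partial_dv$ is bounded below by a positive constant at all nearby contacts. By \eqref{E:Exp} and the observation above, each nearby line in the direction of $x_d$ carries exactly one nearby contact. This defines $g$. In a small neighborhood, \eqref{E:Flat} implies $r\le C(|t-t'|^{1/2}+\sum_{i<d}|x_i-x_i'|)$ and
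\[
x_d'-x_d=-\sum_{i<d}\frac{\partial_iv(z)}{\partial_dv(z)}\,(x_i'-x_i)+O(r^{1+\alpha}).
\]
The coefficients are $\alpha$-H\"older continuous in $z$, so $g$ has the stated regularity.
\end{proof}

\section{Proof of Theorem \ref{T:Sturm}}\label{S:Sturm}

\noindent\textbf{Step 1.} We prove parts (1) and (2). Let $z_0=(t_0,x_0)$ be a contact of order $n$. Then $P=AP_n$, where $A\ne0$ and $P_n(t,x):=e^{t\partial_x^2/2}x^n$. In particular $v(t_0,x_0+x)\sim Ax^n$, so $Z_{t_0}$ is discrete.

Let $z$ be another contact, at a small distance $\ell:=|z-z_0|_*$. Put $r:=\ell^{1+\alpha/2}$ and $q:=\partial_xP(z-z_0)$. By \eqref{E:Exp}, $|P(z-z_0)|\le C\ell^{n+\alpha}$. Hence \eqref{E:Exp} and Taylor's formula for $P$ give
\[
E(z,r,q)\le Cr^{-1}\left(\ell^{n+\alpha}+r^2\ell^{n-2}\right).
\]
By \eqref{E:Grad1},
\begin{equation}\label{E:Slope}
\partial_xv(z)=\partial_xP(z-z_0)+O\left(\ell^{n-1+\alpha/2}\right).
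\end{equation}

Choose $R\ge1$ such that $|P_n(t,x)|\ge|x|^n/2$ when $|x|\ge R|t|^{1/2}$. For small $\epsilon$, \eqref{E:Exp} excludes contacts with $0<R|t-t_0|^{1/2}\le|x-x_0|\le\epsilon$. As $t\to t_0\pm$, the functions
\[
y\mapsto|t-t_0|^{-n/2}\,v\big(t,x_0+|t-t_0|^{1/2}y\big)
\]
converge uniformly on $[-R,R]$ to $AP_n(\pm1,y)$.

The polynomial $P_n(-1,\cdot)$ is a Hermite polynomial, so it has $n$ simple real zeros. Also $P_n(1,y)=\E(y+\xi)^n$, where $\xi$ is standard normal. This has no real zero if $n$ is even, and one simple real zero if $n$ is odd. By \eqref{E:Slope}, at every zero of the rescaled function near a given zero of the limit, the derivative is nonzero and has the same sign as that of the limit. By the observation in Section \ref{S:Set}, there is exactly one such zero. This proves part (1).

By part (1) and compactness, each $t_0\in[t_1,t_2]$ has a neighborhood in which
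\[
N(t,I)=N(t_0,I)\quad\text{for }t<t_0,\qquad N(t,I)=N(t_0,I)-\sum2\lfloor n/2\rfloor\quad\text{for }t>t_0 .
\]
The sum runs over the orders of the finitely many contacts in $\{t_0\}\times I$. This proves part (2).

\medskip\noindent\textbf{Step 2.} For part (3), we must control the contacts that come from time zero or from infinity. We do this by smoothing the noise. Let $\mu:=\mu_1-\mu_2$, and let $\mu^\epsilon$ be its restriction to $[-1/\epsilon,1/\epsilon]$. Let $\phi_\epsilon$ be an even, compactly supported mollifier. Let $\zeta_\epsilon\in C_c^\infty(\R_+^*\times\R)$ take values in $[0,1]$ and tend to $1$ pointwise as $\epsilon\to0$. Define
\[
Y(t,x):=\int_0^t\!\!\int\zeta_\epsilon(s,x)\,\phi_\epsilon(x-y)\,V(\ud s,\ud y).
\]
Let $v^\epsilon$ solve the linear equation $\ud v^\epsilon=\frac12\partial_x^2v^\epsilon\,\ud t+v^\epsilon\,\ud Y$ with initial data $\mu^\epsilon$. The field $Y$ is smooth and compactly supported in $x$, and it vanishes for small $t$. So $v^\epsilon$ is smooth in $x$ and decays at infinity.

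For small $t$ we have $v^\epsilon(t)=\mu^\epsilon*G(t,\cdot)$. Convolution with a Gaussian does not increase the number of sign changes \cite{Karlin}, so $\mathsf S(v^\epsilon(t))\le\mathsf S(\mu)$ for such $t$. Put $U:=Y-\frac12\langle Y\rangle$. By It\^o's formula, $w:=e^{-U}v^\epsilon$ solves, path by path,
\[
\partial_tw=\tfrac12\partial_x^2w+U_x\,\partial_xw+\tfrac12\left(U_{xx}+U_x^2\right)w .
\]
The coefficients are continuous, and bounded on bounded time intervals. For a decaying solution of such an equation, $\mathsf S(w(t))$ is nonincreasing. This is the classical maximum principle argument \cite{Matano}: each component of $\{w\ne0\}$ in a time strip reaches the initial line, and different components cannot cross. Hence $\mathsf S(v^\epsilon(t))\le\mathsf S(\mu)$ for all $t>0$.

\medskip\noindent\textbf{Step 3.} We show that $v^\epsilon(t,x)\to v(t,x)$ in $L^2(\Omega)$. Define
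\[
\calI_\epsilon g(t,x):=\int_0^t\!\!\int\Big(\phi_\epsilon*\big[G(t-s,x-\cdot)\,\zeta_\epsilon(s,\cdot)\,g(s,\cdot)\big]\Big)(y)\,V(\ud s,\ud y),
\]
and let $\calI_0$ be the same operator without $\phi_\epsilon$ and $\zeta_\epsilon$. Convolution with $\phi_\epsilon$ preserves the Gaussian mixtures used in \eqref{E:J}. So for large $\lambda$, all these operators have norm at most $1/2$ with respect to $\sup_{t,x}e^{-\lambda t}\|g(t,x)\|_2/J(t,x)$. Consequently,
\[
v^\epsilon=\sum_{k\ge0}\calI_\epsilon^k(\mu^\epsilon*G),\qquad v=\sum_{k\ge0}\calI_0^k(\mu*G).
\]

Suppose that $g_\epsilon$ is bounded in this norm and that $g_\epsilon(s,y)\to g(s,y)$ in $L^2(\Omega)$ for all $(s,y)$. For each $s<t$, the bracket in the definition of $\calI_\epsilon g_\epsilon$ converges to $G(t-s,x-\cdot)g(s,\cdot)$ in both $L^1(\R;L^2(\Omega))$ and $L^2(\R;L^2(\Omega))$. So does its mollification. Since $\calE(h)\le C(\|h\|_{L^1(\R)}^2+\|h\|^2)$, it follows from \eqref{E:BDG}, \eqref{E:J} and dominated convergence that $\calI_\epsilon g_\epsilon(t,x)\to\calI_0g(t,x)$ in $L^2(\Omega)$. By induction, the first series converges to the second term by term, and its terms have a common geometric bound.

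\medskip\noindent\textbf{Step 4.} Any finite number of sign changes of a continuous function is detected at finitely many rational points. By Steps 2 and 3, a.s.\ $\mathsf S(v(t))\le\mathsf S(\mu)$ for all rational $t>0$.

Let $t_0>0$ be arbitrary, and let $I$ be a compact interval whose endpoints are not in $Z_{t_0}$. By part (1), for rational $t$ slightly below $t_0$, the function $v(t,\cdot)$ has $N(t_0,I)$ simple zeros in $I$. Therefore $N(t_0,I)\le\mathsf S(v(t))\le\mathsf S(\mu)$. Letting $I$ increase to $\R$ proves part (3). \hfill$\square$

\section{Proof of Theorem \ref{T:Frac}}\label{S:Frac}

Define $v$ and $b$ as before. We use two facts from \cite{CK}. First, on compact subintervals of $\R_+^*$, all moments of $u_i(t,x)$ and of its local H\"older quotients are bounded uniformly in $x$; see \cite[Lemma 4.2 and Section 7]{CK}. By Kolmogorov's theorem, $v$ is then continuous, and a.s.\ $|v(t,x)|\le K(1+|x|)^{1/4}$ on such intervals. Second, $\langle v(t),\varphi\rangle\to\langle\mu_1-\mu_2,\varphi\rangle$ in $L^2(\Omega)$ as $t\to0$, for all $\varphi\in C_c(\R)$; see \cite[Theorem 1.7]{CK}.

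By the second fact, it suffices to prove the following for each interval $[t_1,t_2]\subset\R_+^*$: almost surely, if $v(t,\cdot)\equiv0$ for one $t\in[t_1,t_2]$, then this holds for all $t\in[t_1,t_2]$. Translate time so that the interval is $[0,T]$.

Let $\tau$ be the first time in $[0,T]$ at which $v$ vanishes identically, with $\tau=\infty$ if there is none. Restarting the equation at this stopping time shows that $v1_{\{t>\tau\}}$ solves the linear mild equation with zero initial data. It therefore vanishes, by Gronwall's lemma. So we only have to show that $v\equiv0$ on $[0,T]$, a.s.\ on the event $\{v(T,\cdot)\equiv0\}$.

\medskip\noindent\textbf{Step 1.} We first pass to $L^2(\R)$. The adjoint of $\Dxa$ is
\[
A\varphi(x)=\int\left(\varphi(x+y)-\varphi(x)-y\varphi'(x)\right)j(y)\,\ud y,\qquad j(y)=c_\pm|y|^{-1-a}\ \text{ for }\pm y>0 .
\]
Here $c_\pm\ge0$, and both are positive if $|\delta|<2-a$. Let $\omega(x):=(1+x^2)^{-3/4}$. Then $w:=\omega v$ has continuous paths in $L^2(\R)$. We have $A(\omega\varphi)=\omega(A\varphi+B\varphi)$, where
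\[
B\varphi(x):=\frac{A\omega(x)}{\omega(x)}\,\varphi(x)+\int\left(\frac{\omega(x+y)}{\omega(x)}-1\right)\left(\varphi(x+y)-\varphi(x)\right)j(y)\,\ud y .
\]
Fix $\theta\in\,]a-1,a/2[\,$. We claim that $\|B\varphi\|\le C\|\varphi\|_{H^\theta}$.

The part of the integral with $|y|\le1$ has norm at most $C\|\varphi\|_{H^\theta}\int_0^1y^{\theta-a}\ud y$. For the other part, distinguishing the cases $|x'|\ge|x|/2$ and $|x'|<|x|/2$ gives
\[
1_{\{|x'-x|>1\}}\,j(x'-x)\,\frac{\omega(x')}{\omega(x)}\le\frac{C}{(1+|x'-x|)^{1+a}}+\frac{C\,\omega(x')}{(1+|x|)^{a-1/2}} .
\]
Since $a>1$, this kernel defines a bounded operator on $L^2(\R)$, and its integral in $x'$ is bounded. As $|\omega'|+|\omega''|\le C\omega$, the latter bound also gives $|A\omega|\le C\omega$. The claim follows.

Testing the equation for $v$ against $\omega\varphi$, we obtain
\begin{equation}\label{E:w}
\partial_tw=\Dxa w+F+bw\dot W,\qquad\|F(t)\|_{H^{-\theta}}\le C\|w(t)\| ,
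\end{equation}
where $F:=B^*w$.

\medskip\noindent\textbf{Step 2.} The spectrum is now continuous, so we use a convex weight in time in place of the spectral gap. For integers $\kappa\ge1$, let
\[
X(t):=e^{\kappa(t+t^2)}\|w(t)\|,\qquad X^*:=\max_{[0,T]}X .
\]
Write the symbol of $\Dxa$ as $-c_0|\xi|^a-i\vartheta(\xi)$, where $c_0>0$. Put $\lambda(t,\xi):=\big|c_0|\xi|^a-\kappa(1+2t)\big|$.

Take Fourier transforms in \eqref{E:w}. To represent $e^{\kappa(t+t^2)}\hat w(t,\xi)$, integrate forward from $0$ if $c_0|\xi|^a\ge\kappa(1+2t)$, and backward from $T$ otherwise. In both cases, the weighted propagator from time $s$ to time $t$ has modulus
\[
k(t,s,\xi)=\exp\left(-\lambda(t,\xi)|t-s|-\kappa(t-s)^2\right).
\]
Since $(1+|\xi|)^a\le C(\kappa+\lambda(t,\xi))$, the contribution of $F$ to $X(t)$ is at most
\[
CX^*\int_0^T\sup_\xi\left[(1+|\xi|)^\theta k(t,s,\xi)\right]\ud s\le CX^*\int_\R\left(\kappa^{\theta/a}+|s|^{-\theta/a}\right)e^{-\kappa s^2}\ud s\le C\kappa^{\theta/a-1/2}X^* .
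\]
For large $\kappa$, this is at most $X^*/4$.

For $\Lambda>0$, define the martingales
\[
m(t,\xi):=\int_0^t\!\!\int e^{\kappa(s+s^2)+is\vartheta(\xi)-i\xi x}\,1_{\{X(s)\le\Lambda\}}\,(bw)(s,x)\,W(\ud s,\ud x).
\]
They satisfy $\ud\langle m(\cdot,\xi)\rangle_t\le L^2\Lambda^2\ud t$. Fix $\eta$ with $1/a<2\eta<1$. By Lemma \ref{L:Mart} and Plancherel's identity, on $\{X^*\le\Lambda\}$ we have, for all $t\in[0,T]$,
\[
X(t)\le X(0)+X(T)+\tfrac14X^*+R(t),\qquad R(t)^2:=C\int\frac{[m(\cdot,\xi)]_\eta^2}{(1+\lambda(t,\xi))^{2\eta}}\,\ud\xi .
\]
The same lemma and scaling give
\[
\|R(t)\|_p^2\le C_p\Lambda^2\int\lambda(t,\xi)^{-2\eta}\,\ud\xi\le C_p\Lambda^2\kappa^{1/a-2\eta}.
\]
When $t$ changes by at most $1/\kappa$, the quantity $1+\lambda(t,\xi)$ changes by a factor of at most $3$. A union bound over $O(\kappa)$ times therefore shows that $\PP(\sup_tR(t)>\Lambda/8)$ decays faster than any power of $\kappa$, uniformly in $\Lambda$.

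Apply this with $\Lambda=2^i$ for $1\le i\le\kappa^2$. Almost surely, $X^*\le2^{\kappa^2}$ for large $\kappa$. By the Borel--Cantelli lemma, a.s.\ for all large $\kappa$,
\[
X^*\le1\vee2\left(X(0)+X(T)\right).
\]
On $\{v(T,\cdot)\equiv0\}$, the right side does not depend on $\kappa$. Letting $\kappa\to\infty$ gives $w(t)=0$ for all $t\in\,]0,T]$, and $w(0)=0$ by continuity. This proves the first assertion.

\medskip\noindent\textbf{Step 3.} Let $|\delta|<2-a$, and consider the event that $v$ vanishes on a given rational rectangle $]t_1,t_2[\,\times I$, with $I$ open. Test the equation against a countable dense family in $C_c^\infty(I)$. On this event the stochastic integrals over $]t_1,t_2[$ vanish a.s., so
\[
\int v(t,y)\,j(x-y)\,\ud y=0\qquad\text{for all }t\in\,]t_1,t_2[\text{ and }x\in I .
\]
Differentiating repeatedly at a point $x_0\in I$ gives
\[
\int v(t,y)\,j(x_0-y)\,(x_0-y)^{-n}\,\ud y=0\qquad\text{for all }n\ge0 .
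\]
Thus the image of $v(t,y)j(x_0-y)\,\ud y$ under the injective map $y\mapsto1/(x_0-y)$ is a finite measure with compact support, all of whose moments vanish. It is therefore zero. Since $j>0$, we get $v(t,\cdot)\equiv0$. By the first assertion, the event has probability zero. \hfill$\square$

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{L:Holder}]
Fix $\alpha'\in\,]\alpha,\chi[\,$. For $0<t\le t'$ and $r:=|(t,x)-(t',x')|_*$, we have
\[
|G(t,x)-G(t',x')|\le C(r/\sqrt t)^{\alpha'}\left(G(2t,x)+G(2t',x')\right).
\]
This is immediate if $r\ge\sqrt t$, and it follows from the mean value theorem otherwise. Also, for $t\le T$,
\[
G(2t,x-y)e^{\epsilon|y|^2}\le Ce^{2\epsilon|x|^2}G(4t,x-y).
\]
We have $\calE(G(t,\cdot))=Ct^{-\beta/2}$ and $\alpha'+\beta/2<1$. Hence \eqref{E:BDG}, with Minkowski's inequality for the term containing $g_1$, gives
\[
\|I(z)-I(z')\|_p\le Ce^{4\epsilon|x|^2}|z-z'|_*^{\alpha'}\qquad\text{for }z,z'\in[s,T]\times B(x,1).
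\]
Kolmogorov's continuity theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Hermite}]
We use two classical bounds \cite[Lemmas 1.5.2 and 3.2.2]{Thangavelu}:
\[
\sup_x\psi_n(x)^2\le C(1+n)^{-1/6}\quad\text{if }d=1,\qquad\quad\sup_{n,x}\sum_{|\bk|=n}\psi_\bk(x)^2<\infty\quad\text{if }d=2 .
\]
The first bound proves the lemma when $\beta=d=1$, with $\nu=1/12$.

Let $\beta<2\wedge d$. By scaling and rotation invariance, for a constant $C$,
\[
|x-x'|^{-\beta}=C\int_0^\infty\ell^{-\beta-d-1}\int_{\R^d}1_{B(y,\ell)}(x)\,1_{B(y,\ell)}(x')\,\ud y\,\ud\ell .
\]
Let $a_n(\ell)$ be the supremum over $y$ of the squared operator norm of $1_{B(y,\ell)}\Pi_n$. Then
\[
\sum_{|\bk|=n}\calE(\psi_\bk g)=C\int_0^\infty\ell^{-\beta-d-1}\int\big\|\Pi_n(1_{B(y,\ell)}g)\big\|^2\ud y\,\ud\ell\le C\|g\|^2\int_0^\infty a_n(\ell)\,\ell^{-\beta-1}\ud\ell .
\]

Clearly $a_n(\ell)\le1$. Given $F$ in the range of $\Pi_n$, split it orthogonally as $F_1+\dots+F_d$, where $F_i$ involves only indices with $k_i\ge n/d$. Two distinct indices of length $n$ differ in some coordinate other than the $i$th. So the corresponding functions remain orthogonal on the slab $\{|x_i-y_i|<\ell\}$. The first classical bound now gives
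\[
a_n(\ell)\le C\ell\,(1+n)^{-1/6}.
\]
If $d\ge2$, expand $F$ in Hermite functions of $x_3,\dots,x_d$. Each coefficient, as a function of $(x_1,x_2)$, lies in a single Hermite eigenspace on $\R^2$. Integrating over a cylinder that contains the ball and using the second classical bound gives $a_n(\ell)\le C\ell^2$.

Thus, in every dimension and for all $\epsilon\in\,]0,1[\,$,
\[
a_n(\ell)\le C\left(1\wedge\ell^{2\wedge d}\right)^{1-\epsilon}\ell^\epsilon\,(1+n)^{-\epsilon/6}.
\]
For small $\epsilon$, this is integrable against $\ell^{-\beta-1}\ud\ell$. The lemma follows with $\nu=\epsilon/12$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Mart}]
The first assertion follows from the Burkholder--Davis--Gundy inequality in Hilbert space and Kolmogorov's theorem. Neither constant depends on the dimension.

For the second assertion, integration by parts gives $\int k\,\ud m=\int_0^1m(I_y)\,\ud y$, where $m(I_y)$ is the increment of $m$ over the interval $I_y:=\{k>y\}$. The length of $I_y$ is at most $S\wedge(2\lambda^{-1}\log(1/y))$. Bound each increment by $[m]_\eta|I_y|^\eta$ and integrate in $y$.
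\end{proof}

\end{document}
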